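\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}
\newcommand{\ini}{{\rm in}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stability up to the echo threshold]{Gevrey stability up to the echo threshold for the Vlasov--Poisson--Landau system with weak collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

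\begin{abstract}
We consider the Vlasov--Poisson--Landau system on the torus, with Coulomb interaction and small collision frequency $\nu$. For every $r>3$ we prove that the Maxwellian is stable under Gevrey-$r$ perturbations of size $\eps_0\nu^{(r-3)/(3r-3)}$ with polynomial velocity tails. This is the size predicted by the growth of plasma echoes, with no loss in the exponent. The electric field decays like $e^{-ct^{1/r}}$ at all times, and the spatially inhomogeneous part is dissipated on the time scale $\nu^{-1/3}$. The proof uses vector fields with time-dependent coefficients, whose commutators with the transport operator either vanish or are controlled by the collisions.
\end{abstract}

\maketitle

\section{Introduction and main result}

A plasma near equilibrium relaxes in two ways. Free streaming sends the spatial variations of the distribution function to fine scales in velocity, so that the electric field decays although nothing is dissipated. This is Landau damping. Collisions then erase those fine scales, much sooner than their small frequency would suggest. The first mechanism needs very regular data, because the nonlinearity can unmix a wave and produce an echo. The second needs little regularity, but acts only after a long delay. The regularity required of a perturbation should therefore depend on its size relative to the collision frequency. In this work we prove stability under the expected relation between the two, for Coulomb collisions and for all Gevrey classes beyond the range of the collisionless theory.

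For $x\in\mathbb T^3=(\R/2\pi\ZZ)^3$ and $v\in\R^3$, the Vlasov--Poisson--Landau system is
\begin{equation}\label{VPL}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu Q(F,F),\qquad E=-\nabla_x(-\Delta_x)^{-1}\Big(\int F\,dv-1\Big).
\end{equation}
Here $0<\nu\ll1$ is the collision frequency, and
\[
Q(g,u)=\nabla_v\cdot\int\Phi(v-v_*)\big(g(v_*)\nabla u(v)-u(v)\nabla g(v_*)\big)dv_*,\qquad
\Phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+h$. With $\cL h=Q(\mu,h)+Q(h,\mu)$, the perturbation solves
\begin{equation}\label{eq}
\partial_th+v\cdot\nabla_xh+E\cdot\nabla\mu-\nu\cL h=-E\cdot\nabla_vh+\nu Q(h,h),\qquad h|_{t=0}=h_\ini .
\end{equation}
As usual we assume that $F$ has the same mass, momentum and energy as $\mu$:
\begin{equation}\label{cons}
\iint h\,dvdx=0,\qquad\iint vh\,dvdx=0,\qquad\iint|v|^2h\,dvdx+\int|E|^2dx=0 .
\end{equation}
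These identities are preserved by the evolution.

We recall what is known. For $\nu=0$, nonlinear Landau damping was proved by Mouhot--Villani \cite{MV}. It was extended to the Gevrey classes of index $r<3$ in \cite{BMM,GNR}, and to $r=3$ in \cite{IPWW}. Bedrossian \cite{Be2} showed that echoes obstruct such a theory in Sobolev spaces. For fixed $\nu>0$ the Maxwellian is stable by the work of Guo \cite{Guo12}; see \cite{CDL} for polynomial tails.

The \emph{threshold problem} asks, for a given space of data, for the least $\gamma$ such that perturbations of size $\nu^\gamma$ are stable. For Fokker--Planck collisions, Bedrossian \cite{Be1} proved that $\gamma=1/3$ suffices in Sobolev spaces. Bedrossian--Zhao--Zi \cite{BZZ1} proved that any $\gamma>\frac{r-3}{3(r-1)}$ suffices in the Gevrey class of index $r>3$; see also the independent work of Luo \cite{Luo}. For the Landau operator, only the two ends of the scale have been treated. Chaturvedi--Luk--Nguyen \cite{CLN} proved stability in Sobolev spaces with $\gamma=1/3$, and Zhao--Zi \cite{ZZ} showed that norm inflation can occur a logarithmic factor above that size. Bedrossian--Zhao--Zi \cite{BZZ2} obtained $\gamma=0$ for Gevrey index $r<2$. They raised the question of how size and regularity are related for \eqref{VPL} in \cite[Remark 1.10]{BZZ2}, and thresholds for $r>3$ are among the open problems listed in \cite{Be3}. To our knowledge, the best exponent available for \eqref{VPL} when $r>3$ has been the Sobolev exponent $1/3$.

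\subsection{Notations and function spaces}

We write $\jp v=(1+|v|^2)^{1/2}$, $D_v=-i\nabla_v$, $\tau=1+t$ and $\tau_s=1+s$. The torus carries its normalized measure. The Fourier coefficients of $u$ in $x$ are denoted by $u_k$, their Fourier transforms in $v$ by $\hat u_k(\xi)$, and $u_{\ne}=u-u_0$. We put $\rho[u]=\int u\,dv$ and $\rho=\rho[h]$. We write $E[u]$ for the field generated by $\rho[u]$, so that $E[u]_k=-ik|k|^{-2}\rho[u_k]$ for $k\neq0$.

For functions of $v$ we set $(u,u')_m=\int\jp v^{2m}u\overline{u'}\,dv$ and $|u|_m^2=(u,u)_m$. The dissipation norm and its dual are
\[
|u|_{X_m}^2=\int\jp v^{2m-3}\big(|u|^2+|\nabla u|^2+|v\wedge\nabla u|^2\big)dv,\qquad
|S|_{X_m'}=\sup_{u\neq0}\frac{|(S,u)_m|}{|u|_{X_m}} .
\]
Note that $|u|_{X_m}\approx|\jp v^mu|_{X_0}$. Double bars denote the $L^2_x$ norms of these quantities. Throughout, $w=\jp v^7$.

We use the vector fields
\[
Y=t\nabla_x+\nabla_v,\qquad Z=(\nabla_x,Y).
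\]
They commute with each other and with $\partial_t+v\cdot\nabla_x$, and the symbol of $Z$ is $i(k,\xi+kt)$. We write $Z^nu$ for the tensor of all derivatives of order $n$, with its Euclidean norm. In Leibniz's formula, products of tensors are understood to be symmetrized, which does not increase their norms.

The constants $C$, $c$ and those implied by $\lesssim$, $\approx$ may depend on the parameters $r,M,\lambda_\ini$ of Theorem \ref{main} and on the number $\lambda_0$ of Section \ref{sec:weights}. Constants called $C_0$ depend at most on $r$. No constant depends on $\nu$, on time or on the Fourier mode.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Let $r>3$, $M\ge1$ and
\[
\gamma=\frac{r-3}{3(r-1)} .
\]
There is $L=L(r,M)$ such that, for every $\lambda_\ini>0$, there are $\eps_0,\nu_0,c,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $h_\ini$ be real valued and satisfy \eqref{cons} and
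\begin{equation}\label{data}
\eps:=\sup_{n\ge0}\frac{\lambda_\ini^n}{(n!)^r}\|\nabla_{x,v}^nh_\ini\|_L\le\eps_0\nu^\gamma .
\end{equation}
Then \eqref{eq} has a global smooth solution, and for all $t\ge0$, $n\ge0$ and $k\in\ZZ^3$,
\begin{align}
\|Z^nh(t)\|_7&\le C^{n+1}(n!)^r\eps,\label{m1}\\
|\rho_k(t)|&\le C\eps\exp\big(-c(|k|\jp t)^{1/r}\big),\label{m2}\\
\|h_{\ne}(t)\|_7&\le C\eps(1+\nu^{1/3}t)^{-M}.\label{m3}
\end{align}
It is the only solution satisfying \eqref{m1}, and $\|h(t)\|_7\to0$ as $t\to\infty$.
\end{theorem}

\begin{remark}
The exponent $\gamma$ increases from $0$ to $1/3$ as $r$ goes from $3$ to $\infty$. Thus the admissible size exceeds that of \cite{CLN} by the factor $\nu^{-2/(3r-3)}$. The endpoint exponent is allowed in \eqref{data}, whereas the Fokker--Planck theorem of \cite{BZZ1} needs a strictly larger one. Theorem \ref{main} is a stability result: we do not prove that larger perturbations are unstable.
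\end{remark}

\subsection{Origin of the exponent}

The following heuristic comes from \cite{MV,BZZ1} and is not used in the proof. A wave with velocity frequency $\eta$ in the mode $k$ creates a field at time $\eta/k$. Acting on a perturbation of size $\eps$, this field excites the mode $k-1$ with an amplification factor $\eps\eta/k^3$. The chain of echoes starts at $k\approx(\eps\eta)^{1/3}$, and its total amplification is $\exp(c(\eps\eta)^{1/3})$. Collisions destroy the inhomogeneous part of the perturbation at time $T=\nu^{-1/3}$. The chain must start before then, which forces $\eta\lesssim(\eps T^3)^{1/2}$. Gevrey regularity compensates a factor $\exp(c\eta^{1/r})$. Hence we need $(\eps\eta)^{1/3}\lesssim\eta^{1/r}$ at $\eta=(\eps T^3)^{1/2}$, which is the condition $\eps\lesssim\nu^\gamma$.

\subsection{Difficulties and methodologies}

The Fokker--Planck operator is explicit in Fourier variables, and \cite{BZZ1} works with Gevrey multipliers. The Landau operator is quasilinear, and degenerates anisotropically at large velocities, so such multipliers are hard to commute with it. We follow instead the idea of Chen--Li--Xu \cite{CLX}, who studied the smoothing effect for the non-cutoff Boltzmann equation by means of the vector fields
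\begin{equation}\label{H}
H=\phi(t)\nabla_x+\psi(t)\nabla_v,\qquad\phi'=\psi .
\end{equation}
These fields have three useful properties. Leibniz's formula applies to $H^nQ(g,u)$, with explicit constants. The commutator
\begin{equation}\label{comm}
[\partial_t+v\cdot\nabla_x,H]=\psi'\nabla_v
\end{equation}
contains no spatial derivative, so the collisions can control it. Finally, $\nabla_x$ is a combination of two such fields.

We use two members of this family. The first is $Y$, for which $\psi=1$. It measures phase mixing, and was applied to \eqref{VPL} in \cite{CLN}, and to infinite order in \cite{BZZ2}. For the second we choose $\psi$ so that $\int\psi'^2dt\approx\nu$, which is the amount that weak collisions can absorb. Eliminating $\nabla_v$ between the two gives \eqref{m3}, with no hypocoercive functional.

Echoes are estimated on the Volterra equation for $\rho$, in the manner of \cite{BMM,GNR}. The decreasing Gevrey radius gives this equation a finite memory. We show that the whole collision term can therefore be kept as a source until a time slightly beyond $T$. After that time the echoes are already suppressed. To reach the endpoint exponent, we spend a fixed part of the Gevrey radius at times comparable to $T$.

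This treatment of the collisions requires an efficient bound for the action of the field on the distribution, valid for all times. It is supplied by the linear estimate of Section \ref{sec:lin}. There we use ghost weights, which go back to Alinhac \cite{Al}; see \cite{BGM} for their use in mixing problems.

\subsection{Arrangement of the paper}

Section \ref{sec:pre} collects estimates on the collision operator and defines the energy. Section \ref{sec:lin} treats the linearized equation. Enhanced dissipation is proved in Section \ref{sec:ed}, and the echoes are controlled in Section \ref{sec:rho}. In Section \ref{sec:en} we estimate the directional derivatives of all orders and prove Theorem \ref{main}.

\section{Preliminaries}\label{sec:pre}

We use two results from the literature. The first is the coercivity of the linearized Landau operator \cite[Lemma 5 and Corollary 1]{Guo02}. If $P$ is the orthogonal projection of $L^2_v$ onto the span of $\sqrt\mu$, $v\sqrt\mu$ and $|v|^2\sqrt\mu$, then
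\begin{equation}\label{gap}
\re\big(\mu^{-1/2}\cL(\sqrt\mu f),f\big)_0\le-c\,|(I-P)f|_{-1/2}^2 .
\end{equation}
The second is the Penrose stability of the Maxwellian \cite[Proposition 3.3]{GNR}. Let $k\ne0$ and $K^0_k(t)=t\hat\mu(kt)$, and let $*$ denote convolution on $\R_+$. The solution of $\varrho+K_k^0*\varrho=S$ is
\begin{equation}\label{pen}
\varrho=S+G_k*S,\qquad\text{where }|G_k(t)|\le Ce^{-c|k|t}.
\end{equation}

\subsection{The collision operator}

Put $a_g=\Phi*g$ and $b_g=\nabla\cdot a_g=-2(|z|^{-3}z)*g$. Then $\nabla\cdot b_g=-8\pi g$, and
\begin{equation}\label{forms}
Q(g,u)=\nabla\cdot(a_g\nabla u-b_gu)=a_g:\nabla^2u+8\pi gu=\nabla^2:(a_gu)-2\nabla\cdot(b_gu).
\end{equation}
Each field \eqref{H} acts as a derivation on the bilinear expressions $Q(g,u)$, $a_gu$ and $b_gu$. The constants in this subsection depend only on $m$. Bounds like the following ones appear in \cite{CM}; we include the short proof.

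\begin{lemma}\label{lem:Q}
Let $m\ge7$ and $j\ge1$. There is a nonnegative $\chi\in C_c^\infty(\R^3)$, depending on $m$, such that
\begin{gather}
|Q(g,u)|_{X_m'}\lesssim|g|_5|u|_{X_m}+|g|_{X_7}|u|_m,\label{Q1}\\
|Q(\nabla^j\mu,u)|_{X_m'}+|Q(u,\nabla^j\mu)|_{X_m'}\le C^{j+1}j!\,|u|_{X_m},\label{Q2}\\
\re(\cL u-\chi u,u)_m\le-c|u|_{X_m}^2.\label{Q3}
\end{gather}
\end{lemma}

\begin{proof}
Let $q(\xi)=|\xi|+|v\wedge\xi|$. We claim that
\begin{equation}\label{coef}
|a_g\xi\cdot\xi'|\lesssim|g|_5\jp v^{-3}q(\xi)q(\xi'),\qquad
\big|b_g+2\jp v^{-3}v\,\rho[g]\big|\lesssim\jp v^{-3}|g|_{X_7}.
\end{equation}
Where $|v-v_*|\ge\jp v/4$ we have
\begin{gather*}
\Phi(v-v_*)\xi\cdot\bar\xi=\frac{|(v-v_*)\wedge\xi|^2}{|v-v_*|^3}\lesssim\frac{\jp{v_*}^2q(\xi)^2}{\jp v^3},\\
\Big|\frac{v-v_*}{|v-v_*|^3}-\frac v{\jp v^3}\Big|\lesssim\frac{\jp{v_*}}{\jp v^3}.
\end{gather*}
In the remaining region $\jp{v_*}\approx\jp v$. There the kernels $|v-v_*|^{-1}$ and $|v-v_*|^{-2}$ have norms $O(\jp v^{1/2})$ in $L^2$ and $L^{6/5}$ respectively. H\"older's inequality and the embedding $H^1\subset L^6$ then give \eqref{coef}.

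Write $\varpi=\jp v^{2m}$. Then
\[
(Q(g,u),u')_m=-\int(a_g\nabla u-b_gu)\cdot\nabla(\varpi\overline{u'})\,dv,
\]
and $q(\nabla(\varpi u'))\lesssim\varpi(q(\nabla u')+|u'|)$. So \eqref{coef} gives \eqref{Q1}. If $\rho[g]=0$, then $|b_g|\lesssim\jp v^{-3}|g|_{X_7}$, and $|u|_m$ may be replaced by $|u|_{X_m}$ in \eqref{Q1}. Since $\rho[\nabla^j\mu]=0$ and $|\nabla^j\mu|\le C^{j+1}j!\sqrt\mu$, we obtain \eqref{Q2}.

For \eqref{Q3}, integrate by parts in the second form of \eqref{forms}:
\[
\re(Q(\mu,u),u)_m=-\int\varpi\,a_\mu\nabla u\cdot\nabla\bar u+\int\Big(\frac12a_\mu:\nabla^2\varpi+b_\mu\cdot\nabla\varpi+4\pi\mu\varpi\Big)|u|^2 .
\]
Restricting the convolution to $|v_*|\le1$ shows that $a_\mu\xi\cdot\bar\xi\gtrsim\jp v^{-3}q(\xi)^2$. Also $\operatorname{tr}a_\mu=2\jp v^{-1}+O(\jp v^{-2})$. By this and \eqref{coef}, the last bracket equals
\[
\varpi\big((2m-4m)\jp v^{-3}+O(\jp v^{-4})\big).
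\]
Finally, $|(Q(u,\mu),u)_m|\lesssim|u|_5^2\le|u|_{m-2}^2$. The errors carrying the weight $\varpi\jp v^{-4}$ are absorbed outside a large ball, and $\chi$ absorbs them inside it.
\end{proof}

\begin{lemma}\label{lem:J}
Let $e$ be a unit vector, $y\in\R$ and $J=\arctan(e\cdot D_v+y)$. With $U=wu$ we have, uniformly in $e$ and $y$,
\[
|JU|_{X_0}\lesssim|U|_{X_0},\qquad|\re(w\cL u,JU)_0|\lesssim|U|_{X_0}^2 .
\]
\end{lemma}

\begin{proof}
The operator $J$ is bounded and self-adjoint on $L^2$, and it commutes with $\nabla$. From $\arctan y=\int_0^\infty e^{-s}s^{-1}\sin(sy)\,ds$ we get
\[
[J,\varphi]U(v)=\frac1{2i}\int_\R e^{-|s|+isy}\,\frac{\varphi(v+se)-\varphi(v)}s\,U(v+se)\,ds .
\]
Thus $|[J,\varphi]U|_{m'}\lesssim|U|_{m+m'}$ whenever $|\nabla\varphi|\lesssim\jp v^m$. The choices $\varphi=\jp v^{-3/2}$ and $\varphi=v_i$ give the first bound.

By the proof of Lemma \ref{lem:Q}, $w\cL u=-b_\mu\cdot\nabla U+\cL'U$, where $|(\cL'U,V)_0|\lesssim|U|_{X_0}|V|_{X_0}$. For the drift we have
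\[
2\re(b_\mu\cdot\nabla U,JU)_0=([J,b_\mu]\cdot\nabla U,U)_0+8\pi(\mu JU,U)_0 .
\]
This is $O(|U|_{X_0}^2)$, because $|\nabla b_\mu|=|b_{\nabla\mu}|\lesssim\jp v^{-3}$.
\end{proof}

\begin{lemma}\label{lem:tr}
For every unit vector $e$,
\[
\int_\R|\hat u(ye)|^2dy\lesssim|u|_2^2,\qquad
\int_\R\big(|\widehat{a_gu}(ye)|^2+|\widehat{b_gu}(ye)|^2\big)dy\lesssim|g|_5^2|u|_5^2 .
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem on the line, the first integral is at most a constant times the squared norm of $u$ in $L^2(\R e;L^1(e^\perp))$. This gives the first bound. It also gives the bound for $a_gu$, since $|a_g|\lesssim|g|_5$. Next, $|\hat b_g(\xi)|\lesssim|\xi|^{-1}|\hat g(\xi)|$, so $\|b_g\|_{H^1}\lesssim|g|_5$. Hence $b_g$ is bounded in $L^\infty(\R e;L^2(e^\perp))$, and the Cauchy--Schwarz inequality on $e^\perp$ completes the proof.
\end{proof}

\subsection{Gevrey weights and the energy}\label{sec:weights}

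We set
\[
\sigma=\frac1r,\qquad\kappa=\frac{1-3\sigma}{1-\sigma}=3\gamma,\qquad T=\nu^{-1/3},
\]
so that \eqref{data} reads $T^\kappa\eps\le\eps_0$. Since $1-3\sigma<\kappa$, we can fix $\delta>0$ with
\begin{equation}\label{delta}
2\delta<\sigma,\qquad3\delta\le\kappa,\qquad(1+\delta)(4-3\sigma+3\delta)\le3+\kappa .
\end{equation}
Let $T_1=T^{1+\delta}$ and $\theta=(3/4)^\sigma$. We fix an integer $N$, and the weight $L$ of Theorem \ref{main}, by
\begin{equation}\label{N}
N\ge\max\Big\{8,\ 2M,\ \frac{2(1+\delta)}{\delta(1-\theta)}\Big\},\qquad L=7+2N .
\end{equation}

The number $\lambda_0\le\min\{1,\lambda_\ini/4\}$ will be chosen in Section \ref{sec:en}. The Gevrey radius is
\[
\lambda(t)=\lambda_0\exp\Big(-\int_0^t\omega\Big),\qquad
\omega(t)=\frac1\tau\Big(\tau^{-\delta}+\min\Big\{\frac\tau T,\frac T\tau\Big\}^\delta\Big).
\]
The function $\omega$ is decreasing and $\int_0^\infty\omega\le3/\delta$, so $\lambda\approx\lambda_0$. Define
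\[
\alpha_n=(n+1)^{\frac r2-\frac14}\frac{\lambda^n}{(n!)^r},\qquad
\beta_n=\alpha_n\Big(1+\frac{(n+1)^r}\tau\Big)^{5/2},\qquad
\omega_n=-\frac{\beta_n'}{\beta_n}\ge n\omega .
\]
The last factor in $\beta_n$ combines in a single weight the two levels of regularity used in \cite{BMM}. The corresponding Fourier weights are
\[
A(t,y)=\exp\big(r(\lambda(t)y)^\sigma\big),\qquad B(t,y)=A(t,y)(1+y/\tau)^{5/2}.
\]
Indeed, Stirling's formula and Laplace's method give, for fixed real $b$ and all $x\ge0$,
\[
\sum_n(n+1)^b\Big(\frac{x^n}{n!}\Big)^{2r}\approx\jp x^{b-r+1/2}e^{2rx}.
\]
Taking $x=(\lambda y)^\sigma$, we obtain
\begin{equation}\label{AB}
\sum_n\alpha_n^2y^{2n}\approx A^2,\qquad\sum_n(n+1)^i\beta_n^2y^{2n}\approx\jp y^{i\sigma}B^2\quad(i=0,1).
\end{equation}

For $0\le j\le n$, the inequality $n+1\le(j+1)(n-j+1)$ gives
\begin{equation}\label{W1}
\beta_n\binom nj\le(j+1)^{C_0}\binom nj^{1-r}\frac{\lambda^j}{(j!)^r}\,\beta_{n-j},
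\end{equation}
and the same holds with $\alpha$ in place of $\beta$. We also have $\beta_n\le\lambda^{-1}(n+1)^r\beta_{n+1}$, and likewise for $\alpha$. If $j\le n/2$, then $\binom nj\ge2^j$, and $\binom nj\ge2^{j-1}n/j$ when $j\ge1$. Since $r>3$, it follows that
\begin{align}
\beta_n\binom nj&\lesssim3^{-j}\alpha_j\beta_{n-j}&&(0\le j\le n/2),\label{W2}\\
\beta_n\binom nj&\lesssim n\,3^{-j}\alpha_j\beta_{n-j+1}&&(1\le j\le n/2).\label{W3}
\end{align}
When $j\ge1$ derivatives fall on $\mu$, we use the following consequence of \eqref{W1}:
\begin{equation}\label{W4}
C_0^{j+1}j!\,\beta_n\binom nj\le C_0'\lambda_02^{-j}\beta_{n-j}\qquad(1\le j\le n).
\end{equation}

For a function $u$ of $v$, a mode $k$ and a time $t$, put
\[
[u]_k^2=\sum_{p\in\ZZ^3}\jp p^{-6}|k-p|\,\big|\jp{D_v+pt}^{-1}(wu)\big|_0^2 .
\]
The term $p=0$ shows that
\begin{equation}\label{rhok}
|k|\,|\rho[u]|^2\lesssim[u]_k^2 .
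\end{equation}
Let $t_n=n^{1/4}-1$ for $n\ge n_0$ and $t_n=0$ for $n<n_0$, where $n_0$ is an absolute constant fixed in Section \ref{sec:en}. For a solution on $[0,t_*]$ we set $g^n=\beta_nZ^nh$ and
\begin{gather*}
\se_n^2=\sup_{[0,t_*]}\|g^n\|_7^2+\int_0^{t_*}\big(\omega_n\|g^n\|_7^2+\nu\|g^n\|_{X_7}^2\big)dt+\int_{\min\{t_n,t_*\}}^{t_*}\sum_k[g^n_k]_k^2\,dt,\\
\cE=\eps+\Big(\sum_n\se_n^2\Big)^{1/2}.
\end{gather*}

We record three consequences. First,
\begin{equation}\label{CK}
\int_0^{t_*}(n+1)\omega\|g^n\|_7^2dt\le C_0\se_n^2 .
\end{equation}
Second, for each fixed integer $i\ge0$,
\begin{equation}\label{low}
\begin{gathered}
3^{-j}\alpha_j\big(\|Z^{j+i}h\|_7+\tau^i\|Z^jE\|_{L^\infty}\big)\lesssim2^{-j}\cE,\\
\nu^{1/2}\big\|3^{-j}\alpha_jZ^{j+i}h\big\|_{L^2_tX_7}\lesssim2^{-j}\cE .
\end{gathered}
\end{equation}
Here we used $\alpha_j\lesssim(j+1)^{ri}\alpha_{j+i}$. For the field we also used the identity $|\rho[(Z^nh)_k]|=(|k|\jp t)^n|\rho_k|$, with $n=j+i+2$. Third, by \eqref{AB} and $|\hat u(\xi)|\lesssim|u|_2$,
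\begin{equation}\label{ptw}
|\hat h_k(t,\xi)|\lesssim\cE\,A\big(t,|(k,\xi+kt)|\big)^{-1}.
\end{equation}

\section{Estimate for the linearized equation}\label{sec:lin}

Fix $k\in\ZZ^3$, an interval $I=[t_0,t_1]$ and a bounded function $\Omega(t)\ge0$. Put
\[
\|u\|_{\cX_k}^2=\sup_I|u|_7^2+\int_I\big(\Omega|u|_7^2+\nu|u|_{X_7}^2+[u]_k^2\big)dt .
\]
Let $\|S\|_{\cY_k}$ be the infimum, over all decompositions $S=S_1+S_2+\sum_{p\ne k}S_{3,p}$, of
\[
\int_I|S_1|_7dt+\nu^{-1/2}\|S_2\|_{L^2(I;X_7')}+\sum_{p\ne k}\frac{\jp p^3}{|k-p|^{1/2}}\big\|\jp{D_v+pt}(wS_{3,p})\big\|_{L^2(I;L^2_v)} .
\]
Finally, let $\varphi_k=i|k|^{-2}k\cdot\nabla\mu$ for $k\neq0$, let $\varphi_0=0$, and let $\Pi u=\int(1,v,|v|^2)u\,dv$.

\begin{proposition}\label{prop:lin}
There are absolute constants $\nu_0$ and $C_0$ such that, for $0<\nu\le\nu_0$, every solution of
\[
(\partial_t+ik\cdot v+\Omega-\nu\cL)u=\rho[u]\varphi_k+S
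\]
satisfies
\begin{equation}\label{lin}
\|u\|_{\cX_k}\le C_0\big(|u(t_0)|_7+\|S\|_{\cY_k}+\mathbf 1_{k=0}\,\nu^{1/2}\|\Pi u\|_{L^2(I)}\big).
\end{equation}
\end{proposition}

\begin{proof}
All constants in this proof are absolute, and $\chi$ is the function of Lemma \ref{lem:Q} for $m=7$.

\smallskip\noindent{\it Step 1). The dissipative part.} Suppose first that
\begin{equation}\label{diss}
(\partial_t+ik\cdot v+\Omega-\nu\cL+\nu\chi)u=S .
\end{equation}
Write $U=wu$. Let $J$ be either the identity or an operator as in Lemma \ref{lem:J}, possibly depending on time. It is bounded on $L^2$ and on $X_0$, and it commutes with $\jp{D_v+pt}$. Hence
\[
\int_I|(wS,JU)_0|\,dt\lesssim\|S\|_{\cY_k}\|u\|_{\cX_k}.
\]
With $J=1$, inequality \eqref{Q3} bounds the first three terms of $\|u\|_{\cX_k}^2$ by
\begin{equation}\label{rhs}
C\big(|u(t_0)|_7^2+\|S\|_{\cY_k}\|u\|_{\cX_k}\big).
\end{equation}
Next, for $p\ne k$, take $e=(p-k)/|p-k|$ and $J=\arctan(e\cdot(D_v+pt))$. In Fourier variables $\partial_t+ik\cdot v$ becomes $\partial_t-k\cdot\nabla_\xi$, and
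\[
(\partial_t-k\cdot\nabla_\xi)\arctan\big(e\cdot(\xi+pt)\big)=\frac{|k-p|}{1+(e\cdot(\xi+pt))^2}\ge\frac{|k-p|}{\jp{\xi+pt}^2}.
\]
Integrate $\frac d{dt}(JU,U)_0$ over $I$, and use Lemma \ref{lem:J} for the collision terms. We find that $|k-p|\int_I|\jp{D_v+pt}^{-1}U|_0^2dt$ is also bounded by \eqref{rhs}. Summing with the weights $\jp p^{-6}$ gives
\begin{equation}\label{step1}
\|u\|_{\cX_k}\lesssim|u(t_0)|_7+\|S\|_{\cY_k}.
\end{equation}

\smallskip\noindent{\it Step 2). Nonzero modes without the field.} We have $|\chi u|_{X_7'}\lesssim|\jp{D_v}^{-1}U|_0$. So $\|\nu\chi u\|_{\cY_k}\lesssim\nu^{1/2}\|u\|_{\cX_k}$ if $k\ne0$. For small $\nu$ and $k\ne0$, the bound \eqref{step1} therefore remains true when $\nu\chi$ is removed from \eqref{diss}.

\smallskip\noindent{\it Step 3). The zero mode.} We use a splitting in the spirit of \cite{Ca,GMM}. Write $u=u^1+\sqrt\mu f$, where $u^1$ solves \eqref{diss} with $u^1(t_0)=u(t_0)$. Then $f(t_0)=0$ and
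\[
(\partial_t+\Omega-\nu\cL)(\sqrt\mu f)=\nu\chi u^1 .
\]
Moreover $|Pf|_0\lesssim|\Pi u|+|u^1|_{X_7}$. Since $\chi$ has compact support, \eqref{gap} yields
\[
\frac d{dt}|f|_0^2+c\nu|f|_{-1/2}^2\lesssim\nu\big(|u^1|_{X_7}^2+|\Pi u|^2\big).
\]
Consequently $\|\nu\chi u\|_{\cY_0}\lesssim\|u^1\|_{\cX_0}+\nu^{1/2}\|\Pi u\|_{L^2(I)}$. Applying \eqref{step1} to $u^1$, and then to $u$ with the source $S+\nu\chi u$, proves \eqref{lin} for $k=0$.

\smallskip\noindent{\it Step 4). The field.} Let $k\ne0$. As in \cite{CLN}, we compare the Volterra kernel with the collisionless one. Let $y$ solve
\[
(\partial_t+ik\cdot v-\nu\cL)y=0,\qquad y(0)=\varphi_k,
\]
and put $K^\nu_k=-\rho[y]$. For $\nu=0$ this is the kernel $K_k^0$ of \eqref{pen}.

The function $\tilde y=(\nabla_v+ikt)y$ solves the same equation with the source $\nu Q(\nabla\mu,y)+\nu Q(y,\nabla\mu)$. By Step 2 and \eqref{Q2}, both $y$ and $\tilde y$ are bounded in $\cX_k$ on $[0,\infty)$, with $\Omega=0$. Since $\rho[\tilde y]=-iktK^\nu_k$, inequality \eqref{rhok} gives $\int|kt|^2|K^\nu_k|^2dt\lesssim1$. Hence, for $R\ge1$,
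\[
\int_{R/|k|}^\infty\big(|K^\nu_k|+|K^0_k|\big)dt\lesssim R^{-1/2}.
\]
The difference $y-e^{-ik\cdot vt}\varphi_k$ has zero data, and its source is $\nu\cL(e^{-ik\cdot vt}\varphi_k)$. For $t\le R/|k|$ this source is $O(\nu R^2)$ in the norm $|\cdot|_7$. By Step 2, $|K^\nu_k-K^0_k|\lesssim\nu R^3$ on that interval. Thus
\[
\|K^\nu_k-K^0_k\|_{L^1(\R_+)}\lesssim R^{-1/2}+\nu R^4,
\]
uniformly in $k$. Choose $R$ large and then $\nu_0$ small. By \eqref{pen} and a Neumann series, $K^\nu_k$ has a resolvent $G^\nu_k$ that is uniformly bounded in $L^1(\R_+)$.

Let $u^\circ$ be the solution with the same data and source as $u$, but without the term $\rho[u]\varphi_k$. Duhamel's formula gives
\[
\rho[u](t)=\rho[u^\circ](t)+\int_{t_0}^tG^\nu_k(t-s)\,e^{-\int_s^t\Omega}\rho[u^\circ](s)\,ds .
\]
So $\|\rho[u]\|_{L^2(I)}\lesssim\|u^\circ\|_{\cX_k}$. We now regard $\rho[u]\varphi_k$ as a source of type $S_{3,0}$, and Step 2 gives \eqref{lin}.
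\end{proof}

\section{Enhanced dissipation}\label{sec:ed}

From now on, $h$ is a smooth solution of \eqref{eq} and \eqref{cons} on $[0,t_*]$, with data as in Theorem \ref{main}. We assume that
\begin{equation}\label{boot}
T^\kappa\cE\le\eps_1
\end{equation}
for a small constant $\eps_1$, and that the norms $U_n$ defined below are finite and continuous in time.

Define $H$ by \eqref{H} with
\[
\psi'(t)=\nu^{2/3}(1+t/T)^{-3/2},\qquad\psi(0)=0,\qquad\phi(0)=-1 .
\]
Then $0\le\psi\le2$ and $\nu^{-1}\int_0^\infty\psi'^2dt=1/2$. Moreover
\begin{equation}\label{gen}
\psi Y-H=\Theta\nabla_x,\qquad\Theta=t\psi-\phi=1+\int_0^{t/T}\frac{y\,dy}{(1+y)^{3/2}}\approx(1+t/T)^{1/2}.
\end{equation}
Let $W=(Y,H)$. By \eqref{gen}, for $n\le N$ we have pointwise
\begin{equation}\label{WZ}
|Z^nu|+\Theta^n|\nabla_x^nu|\lesssim|W^nu|\lesssim\tau^n|Z^nu|,\qquad|\nabla_vu|\lesssim\tau|Zu| .
\end{equation}
Put $u^n=W^nh$ and $m_n=L-2n$, and set
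\[
U_n=\|u^n\|_{m_n},\qquad V_n=\|u^n\|_{X_{m_n}},\qquad U^2=\sum_{n\le N}U_n^2,\qquad V^2=\sum_{n\le N}V_n^2 .
\]

\begin{proposition}\label{prop:ed}
If $\eps_1$ is small enough, then $U^2+\nu\int_0^{t_*}V^2dt\lesssim\cE^2$ on $[0,t_*]$. In particular,
\begin{equation}\label{ed}
\|h_{\ne}(t)\|_7\lesssim\cE(1+t/T)^{-N/2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply $W^n$ to \eqref{eq}, with $n\le N$, and take the inner product with $u^n$ in the weight $m_n$. By \eqref{Q3}, the operator $\nu\cL$ contributes $-c\nu V_n^2+C\nu\|\tilde\chi u^n\|_0^2$, for some $\tilde\chi\in C_c^\infty(\R^3)$. We estimate the other terms.

\smallskip\noindent\underline{\it The transport commutator.} By \eqref{comm}, it is bounded pointwise by $C\psi'|\nabla_vu^{n-1}|$. Since $m_n\le m_{n-1}-3/2$, its contribution is at most
\[
C\psi'V_{n-1}U_n\le\nu V_{n-1}^2+C\nu^{-1}\psi'^2U_n^2 .
\]

\smallskip\noindent\underline{\it The field.} By \eqref{low} and \eqref{WZ}, $\|W^jE\|_{L^\infty}\lesssim\tau^{-3}\cE$ for $j\le N$. We integrate by parts in the term $E\cdot\nabla_vu^n$. In the terms $W^jE\cdot\nabla_vu^{n-j}$ with $j\ge1$, we use $|\nabla_vu^{n-j}|\lesssim\tau|u^{n-j+1}|$. Together with $W^n(E\cdot\nabla\mu)$, these terms contribute at most $C\tau^{-2}(U^2+\cE^2)$.

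\smallskip\noindent\underline{\it The collision terms.} The components of $W^j\mu$ are bounded multiples of those of $\nabla^j\mu$. By \eqref{Q2}, the commutator with $\nu\cL$ contributes at most $C\nu V_n\sum_{j<n}V_j$. For $Q(u^j,u^{n-j})$ we use \eqref{Q1} and $H^2_x\subset L^\infty_x$. If $j\le N-2$, we put the two additional derivatives on the first factor. Otherwise $n-j+2\le n$, and we put them on the second. In both cases the contribution is at most $C\nu UV^2$.

\smallskip\noindent\underline{\it The local term.} For the zero mode, $\|\tilde\chi u^n_0\|_0\lesssim\|Z^nh\|_{X_7}$. For the other modes we use $\tau\nabla_x=Y+\nabla_x-\nabla_v$ and Poincar\'e's inequality, which give
\[
\|\tilde\chi u^n_{\ne}\|_{L^2_xH_v^{-n-1}}\lesssim\tau^{-n-1}\sum_{i\le n+1}\|Z^iu^n\|_0\lesssim\tau^{-1}\cE .
\]
Interpolation with $H^1_v$ yields $\|\tilde\chi u^n_{\ne}\|_0^2\le\eta V_n^2+C_\eta\tau^{-2}\cE^2$ for every $\eta>0$.

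\smallskip
Altogether,
\begin{multline}\label{Un}
\frac d{dt}U_n^2+c\nu V_n^2\le C\nu\sum_{j<n}V_j^2+C\nu UV^2+C\big(\nu^{-1}\psi'^2+\tau^{-2}\big)U^2\\
+C\tau^{-2}\cE^2+C\nu\|Z^nh\|_{X_7}^2 .
\end{multline}
Multiply by $\eta^n$ with $\eta$ small, and sum over $n$. As long as $U$ is small, the first two terms on the right are absorbed. The last two have time integral $O(\cE^2)$, and $U(0)\lesssim\eps$. Gronwall's inequality and a continuity argument prove the first assertion. Finally $\|h_{\ne}\|_7\le\|\nabla_x^Nh\|_7\lesssim\Theta^{-N}U_N$, which is \eqref{ed}.
\end{proof}

\begin{corollary}\label{cor:n}
Let $\sn(t)=\sup_j(3/4)^j\alpha_j\|Z^jh_{\ne}(t)\|_7$. Then $\sn\le\cE$ at all times, and $\sn\lesssim\cE/\tau$ for $t\ge T_1$.
\end{corollary}

\begin{proof}
The first bound holds because $\alpha_j\le\beta_j$. For the second, note that $|\nabla^iw^{\pm1}|\le C^{i+1}i!\,w^{\pm1}$. By Leibniz's formula, \eqref{W1} and \eqref{AB},
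\[
\sum_j\alpha_j^2\|Z^ju\|_7^2\approx\sum_j\alpha_j^2\|Z^j(wu)\|_0^2\approx\|A(t,|Z|)(wu)\|_0^2 .
\]
Replacing $\lambda$ by $3\lambda/4$ turns $\alpha_j$ into $(3/4)^j\alpha_j$ and $A$ into $A^\theta$. H\"older's inequality in Fourier variables and \eqref{ed} then give
\[
\sn\lesssim\cE^\theta\|h_{\ne}\|_7^{1-\theta}\lesssim\cE(1+t/T)^{-(1-\theta)N/2}.
\]
For $t\ge T_1$ we have $t/T\ge t^{\delta/(1+\delta)}$, and we conclude by \eqref{N}.
\end{proof}

\section{Estimate on the plasma echoes}\label{sec:rho}

In this section $t\le t_*'=\min\{t_*,T_1\}$, and $\|\cdot\|_*$ is the norm of $\ell^2(k\ne0;L^2(0,t_*'))$. Set
\[
\Lambda_k(t)=\tau|k|A(t,|k|\jp t),\qquad\cR=\|\Lambda_k\rho_k\|_* .
\]
The quantity $\cR$ is finite by \eqref{AB}.

\begin{proposition}\label{prop:rho}
If $\eps_1$ is small enough, then $\cR\lesssim T^\kappa\cE$.
\end{proposition}

\begin{proof}
Duhamel's formula for free transport gives $\rho_k+K^0_k*\rho_k=S_k$, where
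\begin{multline*}
S_k(t)=\hat h_{\ini,k}(kt)-i\sum_{l\ne0}\int_0^t(t-s)\,k\cdot E_l(s)\,\hat h_{k-l}(s,k(t-s))\,ds\\
+\nu\int_0^t\hat{\mathcal Q}_k(s,k(t-s))\,ds
\end{multline*}
and $\mathcal Q=\cL h+Q(h,h)$. For $s\le t$ we have
\[
\Lambda_k(t)\le(1+t-s)\,e^{r(|k|(t-s))^\sigma}\Lambda_k(s).
\]
So \eqref{pen} and Young's inequality yield $\cR\lesssim\|\Lambda_kS_k\|_*$. By \eqref{data} and \eqref{AB} with radius $2\lambda_0$, we have $|\hat h_{\ini,k}(kt)|\lesssim\eps\exp(-r(2\lambda_0|k|\jp t)^\sigma)$. Thus the data contribute $O(\eps)$.

The decrease of $\lambda$ produces the factor
\[
\mathcal D=\frac{A(t,|k|\jp t)}{A(s,|k|\jp t)}\le e^{-c(t-s)/\vartheta},\qquad
\vartheta=\frac1{\omega(t)(|k|\tau)^\sigma}\le\bar\vartheta:=\frac{\tau^{1+\delta-\sigma}}{|k|^\sigma}.
\]
If $\tau_s\le\tau/2$, then $(t-s)/\vartheta\ge\tau^{\sigma-\delta}/2$. Hence, with a smaller $c$,
\begin{equation}\label{mem}
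\mathcal D\lesssim(\tau_s/\tau)^3e^{-c(t-s)/\vartheta}.
\end{equation}

In the sum over $l$, put $\zeta=(l,ls)$ and $\zeta'=(k-l,kt-ls)$. These are the frequencies of $Z$ on the two factors, and $\zeta+\zeta'=(k,kt)$. By concavity,
\begin{equation}\label{sub}
A(s,y+y')\le A(s,y)A(s,y')^\sigma\qquad\text{if }y'\le y .
\end{equation}
We denote by $\mathcal J_1$ and $\mathcal J_2$ the contributions to $\Lambda_k|S_k|$ of the regions $|\zeta'|\le|\zeta|$ and $|\zeta'|>|\zeta|$. The contribution of the collisions is $\mathcal J_3$.

\smallskip\noindent\underline{\it Estimate on $\mathcal J_1$.} By \eqref{ptw},
\[
A(s,|\zeta'|)^\sigma|\hat h_{k-l}(s,k(t-s))|\lesssim\cE e^{-c|\zeta'|^\sigma}.
\]
If $l\ne k$, we take instead the geometric mean of \eqref{ptw} and \eqref{ed}. Since $\sigma<1/2$ and $N\ge8$, this gives the same bound with an additional factor $(1+s/T)^{-2}$. Now use \eqref{mem}, \eqref{sub}, and the inequalities
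\[
\frac{|k|}{|l|}\lesssim\jp{\zeta'},\qquad\frac{1+t/T}{1+s/T}\le\frac\tau{\tau_s}.
\]
We obtain
\[
\mathcal J_1\lesssim\cE\sum_{l\neq0}\int_0^t\mathcal K\,e^{-c|\zeta'|^\sigma}\Lambda_l(s)|\rho_l(s)|\,ds,
\]
where $\mathcal K=t-s$ if $l=k$, and
\[
\mathcal K=(t-s)e^{-c(t-s)/\vartheta}(1+t/T)^{-2}\qquad\text{if }l\neq k .
\]
We claim that
\begin{equation}\label{kern}
\mathcal K\lesssim\jp{\zeta'}+T^\kappa|k| .
\end{equation}
If $l=k$, then $t-s\le|\zeta'|$. If $\tau\le4\jp{\zeta'}$, the claim is also clear. In the remaining case we use $k(t-s)=(kt-ls)-(k-l)s$, which gives $|k|(t-s)\ge s-|\zeta'|$. Therefore
\[
2|k|(t-s)\ge t-|\zeta'|\ge\tau/2 .
\]
Let $b=2/(1-\sigma)\in(2,3)$, so that $1-b\sigma=\kappa$. Then
\[
(t-s)e^{-c(t-s)/\vartheta}\lesssim\vartheta^b(t-s)^{1-b}\lesssim\vartheta^b\Big(\frac{|k|}\tau\Big)^{b-1}=(\tau\omega)^{-b}\tau^\kappa|k| .
\]
Since $b\delta\le\kappa<1$, the definition of $\omega$ gives
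\[
(\tau\omega)^{-b}\tau^\kappa\le\tau^\kappa\max\Big\{\frac T\tau,\frac\tau T\Big\}^\kappa\lesssim T^\kappa(1+t/T)^2 .
\]
This proves \eqref{kern}.

The kernel in $\mathcal J_1$ is thus bounded by $CT^\kappa\cE|k|\exp(-c|k-l|^\sigma-c|kt-ls|^\sigma)$. Its sum in $l$ and integral in $s$ is $O(T^\kappa\cE)$, and so is its sum in $k$ and integral in $t$. Schur's test gives
\[
\|\mathcal J_1\|_*\lesssim T^\kappa\cE\cR .
\]

\smallskip\noindent\underline{\it Estimate on $\mathcal J_2$.} Here $|k|\jp t\le2|\zeta'|$, so
\[
\tau|k|^2(t-s)\lesssim|\zeta'|^2\le\tau_s^2(1+|\zeta'|/\tau_s)^{5/2}.
\]
By \eqref{sub}, and by \eqref{ptw} applied to $\rho_l$,
\[
\mathcal J_2\lesssim\cE\sum_{l\neq0}\int_0^te^{-c|\zeta|^\sigma}B(s,|\zeta'|)\,|\hat h_{k-l}(s,k(t-s))|\,ds .
\]
For fixed $l$ and $s$, \eqref{AB} and Lemma \ref{lem:tr} give
\[
\sum_{k\ne0}\int_\R B(s,|\zeta'|)^2|\hat h_{k-l}(s,k(t-s))|^2dt\lesssim\sum_n\|g^n(s)\|_7^2\le\cE^2 .
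\]
Minkowski's inequality yields $\|\mathcal J_2\|_*\lesssim\cE^2$.

\smallskip\noindent\underline{\it Estimate on $\mathcal J_3$.} By the last form in \eqref{forms}, $|\hat{\mathcal Q}_k(\xi)|\lesssim\jp\xi^2|\hat\Gamma_k(\xi)|$, where
\[
\Gamma=\big(a_\mu h+a_h\mu+a_hh,\ b_\mu h+b_h\mu+b_hh\big).
\]
Expand $Z^n\Gamma$ by Leibniz's formula and apply Lemma \ref{lem:tr}. For the terms containing $\mu$ we use \eqref{W1}. For the quadratic terms we use \eqref{W2} and \eqref{low}, placing the Fourier coefficients of the factor of lower order in $\ell^1$. This gives
\[
\Big(\sum_{k\ne0}|k|\int_\R\beta_n(s)^2\big|\widehat{(Z^n\Gamma)}_k(s,k(t-s))\big|^2dt\Big)^{1/2}\lesssim\sum_{j\le n}2^{-j}\|g^{n-j}(s)\|_7 .
\]
At time $s$ and frequency $(k,k(t-s))$, the symbol of $Z$ has modulus $|k|\jp t$. Put
\[
I_k(t,s)=B(s,|k|\jp t)\,|\hat\Gamma_k(s,k(t-s))| .
\]
Square the previous bound, multiply it by $(n+1)\tau_s^{-1-\delta}$, sum over $n$ and integrate in $s$. By \eqref{AB} and \eqref{CK},
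\begin{equation}\label{I}
\sum_{k\ne0}\int_0^{t_*}\!\!\int_0^\infty\tau_s^{-1-\delta}|k|(|k|\tau)^\sigma I_k(t,s)^2\,dt\,ds\lesssim\cE^2 .
\end{equation}

For $s\le t$ we have $\Lambda_k(t)\lesssim\tau|k|^{-3/2}\mathcal D\,B(s,|k|\jp t)$. Since $|k|\bar\vartheta\ge1$, we also have
\[
\int_0^t\mathcal D^2\jp{k(t-s)}^4ds\lesssim|k|^4\bar\vartheta^5 .
\]
The Cauchy--Schwarz inequality therefore gives
\begin{align*}
\mathcal J_3^2&\lesssim\nu^2\tau^{3+\delta}|k|\,\bar\vartheta^5\int_0^t\tau_s^{-1-\delta}I_k^2\,ds\\
&\le\nu^2\tau^{8-6\sigma+6\delta}\int_0^t\tau_s^{-1-\delta}|k|(|k|\tau)^\sigma I_k^2\,ds .
\end{align*}
By \eqref{I} and the last condition in \eqref{delta},
\[
\|\mathcal J_3\|_*\lesssim\nu T_1^{4-3\sigma+3\delta}\cE\le T^\kappa\cE .
\]

\smallskip
We have shown that $\cR\lesssim\eps+T^\kappa\cE\cR+\cE^2+T^\kappa\cE$. The proposition follows from \eqref{boot}.
\end{proof}

\section{Gevrey stability}\label{sec:en}

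\subsection{Quantitative estimate for directional derivatives}

\begin{proposition}\label{prop:en}
If $\lambda_0$ is small enough, depending only on $r$ and $\lambda_\ini$, and then $\eps_1$ is small enough, we have
\[
\cE\le C\eps+C\cE(\cE+\cR).
\]
\end{proposition}

\begin{proof}
Since $Z^nE=E[Z^nh]$, Leibniz's formula gives
\begin{equation}\label{gn}
(\partial_t+v\cdot\nabla_x+\omega_n-\nu\cL)g^n+E[g^n]\cdot\nabla\mu=\mathcal C_n-\mathcal F_n-\mathcal T_n-\mathcal P_n,
\end{equation}
where
\begin{align*}
\mathcal C_n&=\nu\beta_n\sum_{j=1}^n\binom nj\big(Q(Z^j\mu,Z^{n-j}h)+Q(Z^{n-j}h,Z^j\mu)\big)\\
&\quad+\nu\beta_n\sum_{j=0}^n\binom njQ(Z^jh,Z^{n-j}h),\\
\mathcal F_n&=\beta_n\sum_{j=1}^n\binom njZ^{n-j}E\cdot\nabla_vZ^j\mu,\\
\mathcal T_n&=\beta_n\sum_{j\le n/2}\binom njZ^jE\cdot\nabla_vZ^{n-j}h,\\
\mathcal P_n&=\beta_n\sum_{j<n/2}\binom njZ^{n-j}E\cdot\nabla_vZ^jh .
\end{align*}
Put $\se_n^*=\sum_{j=0}^{n+1}2^{-j}\se_{n+1-j}$. Then $\sum_n(\se_n^*)^2\le4\cE^2$.

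The linear part of $\mathcal C_n$ is estimated by \eqref{Q2} and \eqref{W4}. For the quadratic part we use \eqref{Q1}, \eqref{W2} and \eqref{low}, placing the factor of lower order in $H^2_x\subset L^\infty_x$. This gives
\begin{equation}\label{Cn}
\nu^{-1/2}\|\mathcal C_n\|_{L^2(0,t_*;X_7')}\le(C_0\lambda_0+C\cE)\se_n^* .
\end{equation}

\smallskip\noindent{\it Step 1). Times $t\le t_n$.} This step is needed only for $n\ge n_0$. Here $\tau^4\le n$, and so
\begin{equation}\label{early}
\omega_n\ge n\omega\ge n\tau^{-2}\ge n^{1/2}\ge\tau^2\ge\omega^{-1}.
\end{equation}
Take the inner product of \eqref{gn} with $g^n$ in the weight $7$, and use \eqref{Q3}. The terms involving $\chi$ and $E[g^n]\cdot\nabla\mu$ are at most an absolute constant times $\|g^n\|_7^2$. We fix $n_0$ so that they are bounded by $\frac12\omega_n\|g^n\|_7^2$.

After an integration by parts, the term $j=0$ of $\mathcal T_n$ contributes at most $C\cE\|g^n\|_7^2$. Let $\mathcal T_n'$ be the rest of $\mathcal T_n$. Using \eqref{W4}, \eqref{W3} and \eqref{W2} respectively, together with \eqref{low} and $|\nabla_vu|\lesssim\tau|Zu|$, we get
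\begin{align*}
\|\mathcal F_n\|_7&\le C_0\lambda_0\sum_{1\le j\le n}2^{-j}\|g^{n-j}\|_7,\\
\|\mathcal T_n'\|_7&\lesssim\cE\,n\tau^{-2}\sum_{1\le j\le n/2}2^{-j}\|g^{n-j+1}\|_7,\\
\|\mathcal P_n\|_7&\lesssim\cE\,\tau\sum_{j<n/2}2^{-j}\|g^{n-j}\|_7 .
\end{align*}
By \eqref{early} we have $1\le(\omega\omega_n)^{1/2}$ and $\tau+n\tau^{-2}\le2n\omega$. In the last two lines, all the orders that occur are at least $n/2$. Hence the Cauchy--Schwarz inequality in time and \eqref{CK} apply to all three terms. Let $\se_n^\flat$ be the part of $\se_n$ that comes from $t\le t_n$. With \eqref{Cn} we obtain
\begin{equation}\label{flat}
\se_n^\flat\le C_0\|g^n(0)\|_7+(C_0\lambda_0+C\cE)\se_n^* .
\end{equation}

\smallskip\noindent{\it Step 2). Times $t\ge t_n$.} Here $n+1\lesssim\tau^4$. We apply Proposition \ref{prop:lin} to each mode of \eqref{gn}, with $I=[t_n,t_*]$ and $\Omega=\omega_n$, and take the $\ell^2$ norm in $k$. Write $\|S\|_\cY^2=\sum_k\|S_k\|_{\cY_k}^2$. The term $\mathcal C_n$ is of type $S_2$ and is bounded by \eqref{Cn}.

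\smallskip\noindent\underline{\it Estimate on $\mathcal F_n$.} This term is of type $S_{3,0}$. Since $t_{n-j}\le t_n$, \eqref{W4} and \eqref{rhok} give
\[
\|\mathcal F_n\|_\cY\le C_0\lambda_0\sum_{j=1}^n2^{-j}\Big(\int_I\sum_{k\ne0}|k|^{-3}|\rho[g_k^{n-j}]|^2dt\Big)^{1/2}\le C_0\lambda_0\se_n^* .
\]

\smallskip\noindent\underline{\it Estimate on $\mathcal T_n$.} On $I$ we have $\beta_{n-j}\lesssim\tau^{4r}\beta_{n-j+1}$, so the loss of a derivative costs only a power of $\tau$. By \eqref{W2}, and by \eqref{low} with $i\ge4r+3$,
\[
\|\mathcal T_n\|_7\lesssim\cE\tau^{-2}\sum_{j\le n/2}2^{-j}\|g^{n-j+1}\|_7 .
\]
Regarding this term as being of type $S_1$, we get $\|\mathcal T_n\|_\cY\lesssim\cE\se_n^*$.

\smallskip\noindent\underline{\it Estimate on $\mathcal P_n$.} The mode $k$ of $\mathcal P_n$ is $\sum_{p\ne k}S_{3,p}$, with
\[
S_{3,p}=\beta_n\sum_{j<n/2}\binom nj(Z^{n-j}E)_{k-p}\cdot\nabla_v(Z^jh)_p .
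\]
On the mode $p$ we have $D_v+pt=-iY$ and $\nabla_v=Y-ipt$. Therefore
\[
\jp p^3\big|\jp{D_v+pt}\big(w\nabla_v(Z^jh)_p\big)\big|_0\lesssim\jp p^{-4}(1+\tau\mathbf 1_{p\ne0})\sum_{i\le10}|(Z^{j+i}h)_p|_7 .
\]
After multiplication by $3^{-j}\alpha_j$, the right-hand side is at most $C2^{-j}\jp p^{-4}(\cE+\tau\sn)$. By \eqref{W2} and Minkowski's inequality,
\[
\|\mathcal P_n\|_\cY\lesssim\sum_{j<n/2}2^{-j}\Big(\int_I(\cE+\tau\sn)^2\sum_{l\ne0}|l|^{-3}|\rho[g_l^{n-j}]|^2dt\Big)^{1/2}.
\]
For $t\ge T_1$, Corollary \ref{cor:n} gives $\cE+\tau\sn\lesssim\cE$. By \eqref{rhok}, these times contribute $O(\cE\se_n^*)$. For $t\le T_1$ we use $\cE+\tau\sn\lesssim\cE\tau$ and the relation
\[
\tau^2|l|^{-3}\sum_n|\rho[g_l^n]|^2\approx\tau^2|l|^{-3}B(t,|l|\jp t)^2|\rho_l|^2\approx\Lambda_l^2|\rho_l|^2 .
\]
Hence
\[
\Big(\sum_n\|\mathcal P_n\|_\cY^2\Big)^{1/2}\lesssim\cE(\cE+\cR).
\]

\smallskip\noindent\underline{\it The conserved moments.} If $n\ge1$, integration by parts and the first two identities in \eqref{cons} give $\Pi g_0^n=0$. If $n=0$, then \eqref{cons} and \eqref{low} give $|\Pi g^0_0|\lesssim\|E\|_{L^2}^2\lesssim\tau^{-2}\cE^2$.

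\smallskip\noindent{\it Step 3). Summation.} The initial value $\|g^n(t_n)\|_7$ in Step 2 is bounded by \eqref{flat}, or equals $\|g^n(0)\|_7$ if $n<n_0$. Also $\sum_n\|g^n(0)\|_7^2\lesssim\eps^2$, because $\lambda_0\le\lambda_\ini/4$. Taking the $\ell^2$ norm in $n$ of the preceding bounds, we find
\[
\cE\le C\eps+C_0\lambda_0\cE+C\cE(\cE+\cR).
\]
It remains to choose $\lambda_0$ with $C_0\lambda_0\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent{\it Step 1). Local solutions.} For fixed $\nu$, local solutions are obtained by the standard iteration in which the field and the first argument of $Q$ are taken from the previous iterate; see \cite{Guo12,CDL} for the local theory of \eqref{VPL}. The linear problems are parabolic in $v$, because \eqref{coef} gives $a_{\mu+h}\ge a_\mu/2$ for small $h$. We check that the iteration can be carried out in our norms.

Let $G=\sum_{n\le n_1}\|g^n\|_7^2$. Repeat the computation in Step 1 of the proof of Proposition \ref{prop:en}, for all $n\le n_1$ and pointwise in time. The terms $\chi g^n$, $E[g^n]\cdot\nabla\mu$, $\mathcal F_n$ and $\mathcal P_n$ are now estimated without \eqref{early}, and contribute at most $C\tau G$. No derivative of order greater than $n_1$ occurs when $n_1$ is large. So, as long as $G$ is small,
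\[
G'+c\sum_{n\le n_1}\big(\omega_n\|g^n\|_7^2+\nu\|g^n\|_{X_7}^2\big)\le C\tau G,
\]
with constants independent of $n_1$. The same computation, together with \eqref{Un}, bounds the iterates on a short time interval. Their differences are estimated in the norm $\|\cdot\|_7$ by \eqref{Q1} and \eqref{Q3}, and this estimate also gives the uniqueness assertion.

Thus the solution can be continued as long as $U$ and $\sum_n\|g^n\|_7^2$ stay small. The terms in the individual energy identities are summable over $n$, and the last term of $\se_n^2$ vanishes for all but finitely many $n$. It follows that $\cE$ is finite and depends continuously on $t_*$. At $t_*=0$ we have $\cE\lesssim\eps$.

\smallskip\noindent{\it Step 2). Global bounds.} As long as \eqref{boot} holds, Propositions \ref{prop:rho} and \ref{prop:en} give
\[
\cE\le C_1\eps+C_1T^\kappa\cE^2
\]
for some constant $C_1$. Decrease $\eps_1$ so that $C_1\eps_1\le1/2$. Then $\cE\le2C_1\eps$, and hence $T^\kappa\cE\le2C_1\eps_0$. If $\eps_0$ is small, this is at most $\eps_1/2$, so \eqref{boot} can never fail. By Proposition \ref{prop:ed}, $U\lesssim\eps$ as well. The solution is therefore global, and $\cE\le2C_1\eps$ for every $t_*$.

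Now \eqref{m1} follows from the definition of $\cE$. Estimate \eqref{m2} is \eqref{ptw} at $\xi=0$, and \eqref{m3} is \eqref{ed}.

Finally, Proposition \ref{prop:ed} shows that $\int_0^\infty\|h\|_7^2dt\le\int_0^\infty V_0^2dt<\infty$. The proof of \eqref{Un} for $n=0$, with the weight $7$ in place of $m_0$, bounds $\frac d{dt}\|h\|_7^2$ from above by an integrable function. Hence $\|h(t)\|_7$ has a limit as $t\to\infty$, and this limit is zero. \qed

\begin{thebibliography}{99}

\bibitem{Al} S.~Alinhac. The null condition for quasilinear wave equations in two space dimensions I. {\em Invent. Math.}, 145:597--618, 2001.

\bibitem{Be1} J.~Bedrossian. Suppression of plasma echoes and Landau damping in Sobolev spaces by weak collisions in a Vlasov--Fokker--Planck equation. {\em Ann. PDE}, 3:Paper No.~19, 2017.

\bibitem{Be2} J.~Bedrossian. Nonlinear echoes and Landau damping with insufficient regularity. {\em Tunis. J. Math.}, 3:121--205, 2021.

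\bibitem{Be3} J.~Bedrossian. A brief introduction to the mathematics of Landau damping. arXiv:2211.13707.

\bibitem{BGM} J.~Bedrossian, P.~Germain, and N.~Masmoudi. On the stability threshold for the 3D Couette flow in Sobolev regularity. {\em Ann. of Math.}, 185:541--608, 2017.

\bibitem{BMM} J.~Bedrossian, N.~Masmoudi, and C.~Mouhot. Landau damping: paraproducts and Gevrey regularity. {\em Ann. PDE}, 2:Paper No.~4, 2016.

\bibitem{BZZ1} J.~Bedrossian, W.~Zhao, and R.~Zi. Landau damping, collisionless limit, and stability threshold for the Vlasov--Poisson equation with nonlinear Fokker--Planck collisions. arXiv:2402.14082.

\bibitem{BZZ2} J.~Bedrossian, W.~Zhao, and R.~Zi. Landau damping and the long-time collisionless limit of the Vlasov--Poisson--Landau equation. arXiv:2508.17420.

\bibitem{Ca} R.~E. Caflisch. The fluid dynamic limit of the nonlinear Boltzmann equation. {\em Comm. Pure Appl. Math.}, 33:651--666, 1980.

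\bibitem{CDL} C.~Cao, D.~Deng, and X.~Li. The Vlasov--Poisson--Boltzmann/Landau system with polynomial perturbation near Maxwellian. arXiv:2111.05569.

\bibitem{CM} K.~Carrapatoso and S.~Mischler. Landau equation for very soft and Coulomb potentials near Maxwellians. {\em Ann. PDE}, 3:Paper No.~1, 2017.

\bibitem{CLN} S.~Chaturvedi, J.~Luk, and T.~T. Nguyen. The Vlasov--Poisson--Landau system in the weakly collisional regime. {\em J. Amer. Math. Soc.}, 36:1103--1189, 2023.

\bibitem{CLX} J.-L. Chen, W.-X. Li, and C.-J. Xu. Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials. arXiv:2305.02861.

\bibitem{GNR} E.~Grenier, T.~T. Nguyen, and I.~Rodnianski. Landau damping for analytic and Gevrey data. {\em Math. Res. Lett.}, 28:1679--1702, 2021.

\bibitem{GMM} M.~P. Gualdani, S.~Mischler, and C.~Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. {\em M\'em. Soc. Math. Fr.}, 153, 2017.

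\bibitem{Guo02} Y.~Guo. The Landau equation in a periodic box. {\em Comm. Math. Phys.}, 231:391--434, 2002.

\bibitem{Guo12} Y.~Guo. The Vlasov--Poisson--Landau system in a periodic box. {\em J. Amer. Math. Soc.}, 25:759--812, 2012.

\bibitem{IPWW} A.~D. Ionescu, B.~Pausader, X.~Wang, and K.~Widmayer. Nonlinear Landau damping and wave operators in sharp Gevrey spaces. Preprint, 2024.

\bibitem{Luo} Y.~Luo. Weak collision effect on nonlinear Landau damping for the Vlasov--Poisson--Fokker--Planck system. arXiv:2401.05601.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. {\em Acta Math.}, 207:29--201, 2011.

\bibitem{ZZ} W.~Zhao and R.~Zi. Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov--Poisson--Landau equation. arXiv:2611.20080.

\end{thebibliography}

\end{document}
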